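# Tame metrics are generically Carnot–Carathéodory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the generic local geometry of metric spaces definable in o-minimal expansions of the real field. A definable metric space of finite Hausdorff dimension has a finite stratification on whose pieces a ball–box theorem holds and the tangent cones are nilpotent Lie groups with dilations. In polynomially bounded structures, and so for semialgebraic and globally subanalytic metrics, the pieces are locally bi-Lipschitz to weighted Carnot–Carathéodory spaces. Their filtrations are complete invariants for generic definable bi-Lipschitz equivalence, and all admissible filtrations occur. We deduce that separable definable length spaces in these structures are generically sub-Finsler, and we determine which strata locally embed bi-Lipschitzly in Euclidean space.

## 1. Introduction

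Fix an o-minimal expansion $\mathcal R$ of the real field. A *definable metric space* $(Z,d)$ is a definable set with a definable metric. Let $\Lambda$ be the field of exponents $w$ for which $t\mapsto t^w$ is definable. The semialgebraic and globally subanalytic structures are polynomially bounded, with $\Lambda=\mathbb Q$. We write $B(x,r)$ for closed $d$-balls.

### Previous results

Walsberg [W1] proved that a separable definable metric space is definably homeomorphic to a definable set with its Euclidean topology. Its metric geometry can be far from Euclidean. His thesis [W2] gives examples coming from snowflakes, Carnot groups and sub-Riemannian metrics. The strongest general metric result I know is due to Maříková and Walsberg [MW]: Hausdorff dimension is definable in families, lies in $\Lambda\cup\{\infty\}$, and equals packing dimension. These results leave open what an arbitrary definable metric looks like near a typical point.

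Ball–box and nilpotent tangent theorems are classical for metrics *constructed from vector fields* [NSW, Mit, KV, Se]. Known converses assume, for example, a geodesic metric with a transitive family of symmetries [Be, LD1], or a doubling measure and unique tangents [LD2].

We show that definability alone produces the vector fields. No homogeneity, doubling property or existence of rectifiable curves is assumed.

### New results

**Theorem A (structure).** Let $(Z,d)$ be a definable metric space. Assume either that $Z$ has finite Hausdorff dimension, or that $Z$ is separable and $\mathcal R$ is polynomially bounded. Fix $k\ge2$. Then $Z$ has a finite partition into definable *strata*, each definably homeomorphic to an open set $M\subseteq\mathbb R^n$ for some $n$, with the following properties for the restricted metric on $M$.

There are definable vector fields $X_1(x,r),\dots,X_n(x,r)$ which, near each point, form a $C^k$ frame for all small $r>0$. There are also nilpotent Lie groups $G_x=(\mathbb R^n,*_x)$ with proper left-invariant metrics $d_x$ inducing their topology. Both $*_x$ and $d_x$ depend definably and continuously on $x$. Put
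$$\Phi_{x,r}(u)=\exp\Big(\sum_i u_iX_i(\cdot,r)\Big)(x).$$
The following hold locally uniformly in $x\in M$.

1. For some $C$ and all small $r$,
$$\Phi_{x,r}\{|u|\le 1/C\}\subseteq B(x,r)\subseteq\Phi_{x,r}\{|u|\le C\}.$$
2. On each bounded set, $\Phi_{x,r}$ is an embedding for small $r$, and $r^{-1}d(\Phi_{x,r}u,\Phi_{x,r}v)\to d_x(u,v)$ uniformly. Whenever $x_j\to x$ and $r_j\to0$, the spaces $(M,d/r_j,x_j)$ converge to $(G_x,d_x,0)$ in the pointed Gromov–Hausdorff sense.
3. There is a continuous definable matrix $\bar A(x)$, whose eigenvalues are real and at least $1$, such that for each $\lambda>0$ the map $\delta_\lambda=\lambda^{\bar A(x)}$ is an automorphism of $G_x$ multiplying $d_x$ by $\lambda$.
4. Lebesgue measure is locally doubling, and
$$\operatorname{vol}B(x,r)\asymp|\det(X_1,\dots,X_n)(x,r)|=r^{\operatorname{tr}\bar A(x)+o(1)}.$$

The interiors of the strata in $Z$ form a dense open definable set. There, the theorem describes $Z$ itself.

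A *weighted frame* on an open set $M\subseteq\mathbb R^n$ is a $C^2$ frame $Y_1,\dots,Y_n$ with weights $0<w_1\le\dots\le w_n$, such that the subbundles $H_w=\operatorname{span}\{Y_i:w_i\le w\}$ satisfy
$$[H_a,H_b]\subseteq H_{a+b}.$$
The bracket makes $\operatorname{gr}_x=\bigoplus_w H_w(x)/H_{<w}(x)$ a graded nilpotent Lie algebra. Put $\operatorname{Exp}_x(u)=\exp(\sum u_iY_i)(x)$. For nearby points, the *weighted Carnot–Carathéodory quasi-distance* is
$$q(x,\operatorname{Exp}_x u)=\max_i|u_i|^{1/w_i}.$$

**Theorem B (classification).** Let $\mathcal R$ be polynomially bounded.

1. For every separable definable metric space, the strata can be chosen to carry definable $C^k$ weighted frames, with weights in $\Lambda\cap[1,\infty)$, such that $d\asymp q$ locally. The Lie algebra of $G_x$ is $\operatorname{gr}_x$, and
$$d(x,\operatorname{Exp}_xu)=(1+o(1))\,d_x(0,u)\qquad(u\to0),$$
locally uniformly in $x$. Each stratum is locally Ahlfors regular of dimension $\sum w_i$.
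2. The metric determines the filtration $(H_w)$. A $C^1$ map $f$ between two such strata is locally Lipschitz if and only if $Df(H_w)\subseteq H'_w$ for all $w$.
3. Conversely, for every definable weighted frame of class $C^{\lceil w_n\rceil+1}$ with weights in $\Lambda\cap[1,\infty)$, each point has a neighbourhood carrying a definable metric $d\asymp q$.

Definable maps are generically $C^1$. So the generic germs of separable definable metrics, up to definable bi-Lipschitz equivalence, are exactly the generic germs of these filtrations, up to definable diffeomorphism. Part 1 also shows that the Hausdorff measure of a nonempty $Z$ in its Hausdorff dimension is positive and $\sigma$-finite.

**Corollary C (length spaces).** Let $\mathcal R$ be polynomially bounded. On a dense open definable subset, a separable definable length metric is locally *equal* to the sub-Finsler distance of a definable equiregular bracket-generating distribution with a continuous definable norm. The tangent cones there are Carnot groups.

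**Theorem D (Euclidean embeddings).** For a stratum $M$ as in Theorem B, the following are equivalent:

1. Each point of $M$ has a neighbourhood in $M$ that embeds bi-Lipschitzly in a Euclidean space.
2. Each $G_x$ embeds bi-Lipschitzly in a Euclidean space.
3. The weight-one layer of each $\operatorname{gr}_x$ is central.

These embeddings need not be definable.

The hypotheses cannot simply be dropped. On a short interval, the $\mathbb R_{\exp}$-definable metric $1/|\log|x-y||$ is nowhere locally doubling, and $|x-y|\,|\log|x-y||$ is not equivalent to a power of $|x-y|$. The theorems concern individual strata and do not describe how the strata fit together.

### Method

Consider the definable families of maps that move points a $d$-distance $O(r)$. Modulo a high power of $r$, they form a subgroup of a nilpotent group. A definable subgroup of $\mathbb R$ containing $\mathbb Z$ is all of $\mathbb R$, so our subgroup is closed under real powers. It therefore comes from a Lie algebra of vector fields. This argument, in Section 3, is the main new step.

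We use standard o-minimal facts [vdD], Walsberg's theorem, and the following two results.

* **Tube bound** [YC, Ch. 5]. For a definable family of subsets of a fixed bounded set in $\mathbb R^n$, each of dimension $<n$, the $s$-neighbourhoods have volume at most $Cs$ for $s\le1$.
* **Miller's theorem** [Mil, Prop. 5.2]. If $\mathcal R$ is polynomially bounded and $f(x,r)$ is definable, there is a finite set $F\subset\Lambda$ such that, as $r\to0$, each $f(x,\cdot)$ is eventually zero or asymptotic to $cr^w$ with $c\ne0$ and $w\in F$.

## 2. Generic uniformity

A space of finite Hausdorff dimension is separable. By Walsberg's theorem, cell decomposition and induction on dimension, it suffices to treat the following situation:

> $U\subseteq\mathbb R^n$ is open and definable, $n\ge1$, and $d$ is a definable metric inducing its Euclidean topology. Either $\dim_H(U,d)<\infty$ or $\mathcal R$ is polynomially bounded.

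We must find a dense open definable $M\subseteq U$ with the stated properties.

"For generic $x$" means for all $x$ outside some definable set of dimension $<n$. A *germ* is a definable function $f(x,r)$ defined, for generic $x$, for all small $r>0$. We identify germs that agree in this sense. Let $\mathcal O$ be the ring of germs for which
$$\bar f(x)=\lim_{r\to0}f(x,r)$$
is finite for generic $x$. Put $\theta=r\partial_r$.

**Lemma 1.**

(a) Suppose a definable property of $(x,r)$ holds, for generic $x$, for all small $r$. Then a generic point has a neighbourhood $V$ such that the property holds on some $V\times(0,r_0)$.

(b) Let $f\in\mathcal O$ and $l\in\mathbb N$. A generic point has a neighbourhood $V$ such that $f$ is $C^l$ on some $V\times(0,r_0)$ and $f(\cdot,r)\to\bar f$ in $C^l(V)$. In particular $\partial_{x_i}\mathcal O\subseteq\mathcal O$.

(c) If $f\in\mathcal O$, then $\theta f\in\mathcal O$ and $\overline{\theta f}=0$.

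*Proof.* (a) The supremum of the admissible thresholds $r_0(x)\le1$ is definable and generically positive. It is therefore positive and continuous near a generic point.

(b) The function
$$\omega(x)=\limsup_{(y,r)\to(x,0)}\min(1,|f(y,r)-\bar f(y)|)$$
is definable. If it were not generically zero, it would exceed some $\eta>0$ on an open set. This contradicts (a) applied to $|f-\bar f|<\eta$. So convergence is uniform near a generic point.

The set where $f$ is not $C^l$ has dimension at most $n$, so its generic fibre over $U$ is finite. Part (a) gives the smoothness assertion.

Apply uniform convergence to $\partial_if/(1+|\partial_if|)$. If $\partial_if\notin\mathcal O$, then $\partial_if$ tends uniformly to $+\infty$ or to $-\infty$ on a ball where $f$ is uniformly bounded. This contradicts the mean value theorem. Now iterate.

(c) For generic $x$, the function $r\partial_rf$ has a limit in $[-\infty,\infty]$. If the limit were nonzero, $f$ would be unbounded. ∎

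**Lemma 2.** There is an integer $N\ge1$ such that, near a generic point, for some $C$ and all small $r$,
$$\{y:|y-x|\le r^N\}\subseteq B(x,r)\subseteq\{y:|y-x|\le Cr\}.$$

*Proof.* Put $\sigma(x,r)=\sup\{|y-x|:y\in B(x,r)\}$. Suppose $\sigma/r\to\infty$ on an open set. Choose definably $g(x,r)\in B(x,r)$ with $|g-x|\ge\sigma/2$. Apply Lemma 1 to $(g-x)/|g-x|$ and $r/\sigma$. We obtain a closed Euclidean ball $V\subset U$ with centre $p$, a unit vector $e$, and $K(r)\to\infty$ such that
$$(g(x,r)-x)\cdot e\ge K(r)r\qquad(x\in V).$$
The orbit of $p$ under $g(\cdot,r)$ leaves $V$ within $1+\operatorname{diam}V/(K(r)r)$ steps. Hence $d(p,U\setminus V)\le r+\operatorname{diam}V/K(r)\to0$. This is impossible, since $V$ is a $d$-neighbourhood of $p$. Thus $\sigma/r\in\mathcal O$, and Lemma 1 gives the second inclusion.

Let $\iota(x,r)>0$ be the supremum of the radii $s\le1$ for which the Euclidean $s$-ball about $x$ lies in $B(x,r)$. We need $\iota>r^N$ as germs. In the polynomially bounded case this follows from Miller's theorem.

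Otherwise take $N>\dim_H U$. If the inequality fails, then $\iota\le r^N$ on some $V\times(0,r_0)$, with $V$ a bounded open ball. For $x\in V$ and small $r$, the set $B(x,r)\cap V$ contains no Euclidean ball of radius greater than $(2r)^N$. Indeed, such a ball, with centre $y$, would lie in $B(y,2r)$. So $B(x,r)\cap V$ lies within $(2r)^N$ of its boundary. By the tube bound its volume is $O(r^N)$, uniformly in $x$. The mass distribution principle gives $\dim_HV\ge N$, a contradiction. ∎

Fix $m=N+1$. Near a generic point,
$$|y-z|=O(r^m)\quad\Longrightarrow\quad d(y,z)=o(r).\tag{1}$$

## 3. The Lie algebra of a definable metric

Regard elements of $r\mathcal O^n$ as vector fields in $x$ depending on $r$. By Lemma 1,
$$[r^a\mathcal O^n,r^b\mathcal O^n]\subseteq r^{a+b}\mathcal O^n.$$
Hence $\mathfrak n=r\mathcal O^n/r^m\mathcal O^n$ is a nilpotent real Lie algebra. It acts by derivations on $\mathcal A=\mathcal O/r^m\mathcal O$. Write $*$ for its Baker–Campbell–Hausdorff (BCH) product.

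Flows need not be definable, but their truncations
$$E(Y)=\sum_{j<m}\frac{Y^j(\mathrm{id})}{j!}$$
are. For $Y\in r\mathcal O^n$, Taylor's formula and Lemma 1 give
$$\exp(tY)=E(tY)+O(r^m),\tag{2}$$
uniformly near a generic point and for bounded $t$.

Let $\Gamma$ be the set of families of maps $g=x+v(x,r)$, with $v\in r\mathcal O^n$, taken modulo $r^m\mathcal O^n$. We compose such families at a fixed value of $r$. By Lemma 1, substitution of $g$ induces the algebra endomorphism
$$g^*=\sum_{|\alpha|<m}\frac{v^\alpha}{\alpha!}\,\partial^\alpha\tag{3}$$
of $\mathcal A$. It determines $g$, and $(g^*-1)^m=0$.

The logarithm of a unipotent automorphism is a derivation. The derivation $\log g^*$ is also a differential operator with coefficients in $r\mathcal A$. A differential operator is determined by its values on polynomials, so
$$\log g^*=\sum_i(\log g^*)(x_i)\,\partial_i\in\mathfrak n.$$
Conversely, Taylor's formula along the flow, together with (2), gives $E(Y)^*=e^Y$. Thus $E:\mathfrak n\to\Gamma$ is a bijection, $\Gamma$ is a group, and
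$$E(W)\circ E(Y)=E(Y*W).$$

Define
$$\Gamma_d=\{g\in\Gamma:d(x,g(x,r))\in r\mathcal O\},\qquad L=\{Y\in r\mathcal O^n:E(Y)\in\Gamma_d\}.$$
The set $\Gamma_d$ is well defined by (1). If $g\in\Gamma_d$, its displacement bound is uniform near a generic point. So $d(h(x),g(h(x)))=O(r)$ for every $h\in\Gamma$. By the triangle inequality, $h\in\Gamma_d$ if and only if $g\circ h\in\Gamma_d$. Hence $\Gamma_d$ is a subgroup.

**Proposition 3.**

(a) If $Y\in L$, then $d(x,\exp(tY)x)=O(r)$, uniformly near a generic point and for bounded $t$.

(b) $L$ is a Lie algebra and an $\mathcal O$-module, and $r^N\mathcal O^n\subseteq L\subseteq r\mathcal O^n$.

(c) $L$ is free of rank $n$.

(d) $\theta L\subseteq L$.

*Proof.* (a) The set $\{t\in\mathbb R:E(tY)\in\Gamma_d\}$ is a subgroup of $\mathbb R$ containing $1$. It is definable, because limits and fibre dimensions are definable. By o-minimality it contains an interval, so it equals $\mathbb R$.

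Apply Lemma 1 on $U\times\mathbb R$ to $d(x,E(tY)x)/r$. It is locally uniformly bounded outside a definable set of dimension at most $n$. Choose $t_0$ over which this set has a fibre of dimension $<n$. By (1) and (2), near a generic point the required bound holds for $|t-t_0|\le\eta$, for some $\eta>0$. Writing $x=\exp(t_0Y)x'$ and using the triangle inequality gives the bound for $|t|\le\eta$. Iteration gives it for bounded $t$.

(b) The image of $L$ in $\mathfrak n$ is closed under $*$ and, by (a), under real multiples. Any two of its elements generate a finite-dimensional nilpotent Lie algebra $\mathfrak h$. A connected Lie group is generated by the one-parameter subgroups of any generating set of its Lie algebra. Applying this to $(\mathfrak h,*)$ shows that $\mathfrak h$ lies in the image of $L$. So $L$ is a real Lie algebra.

For $f\in\mathcal O$, the flow of $fY$ is a reparametrized flow of $Y$. That is, $\exp(fY)x=\exp(\tau Y)x$ with $\tau$ bounded. Part (a), (1) and (2) give $fY\in L$. Lemma 2 gives $r^N\mathcal O^n\subseteq L$.

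(c) Let $S(x,r)$ be the set of velocities $\gamma'(0)$ of polynomial curves $\gamma$ of degree at most $N$ with
$$\gamma(0)=x,\qquad\gamma([-1,1])\subseteq B(x,r).$$
This family is definable and increasing in $r$. For generic $x$ and small $r$, Lemma 2 shows that $S(x,r)$ is compact, contains the Euclidean ball of radius $r^N$, and lies in a ball of radius $O(r)$. Put
$$\Omega(x,r)=\max\{|\det(v_1,\dots,v_n)|:v_i\in S(x,r)\},$$
and choose maximizers $X_1(x,r),\dots,X_n(x,r)$ definably.

We have $r^{nN}\le\Omega=O(r^n)$. The definable function $\theta\Omega/\Omega$ therefore has a finite limit as $r\to0$. Integrating, for generic $x$ and every $\lambda>0$,
$$\Omega(x,\lambda r)/\Omega(x,r)\ \text{ has a finite positive limit.}\tag{4}$$

We first show that $X_i\in L$. Choose definably a curve
$$g_t(x,r)=x+tX_i+t^2v_2+\dots+t^Nv_N$$
witnessing $X_i\in S(x,r)$. By Lemma 2 and equivalence of norms on polynomials, $X_i$ and the $v_j$ lie in $r\mathcal O^n$. For every real $t\in[-1,1]$ we have $g_t\in\Gamma_d$, so $\log g_t^*$ lies in the real vector space $L/r^m\mathcal O^n$. By (3), $\log g_t^*$ is a polynomial in $t$ with linear coefficient $X_i$. The coefficients of a polynomial are real linear combinations of its values. Hence $X_i\in L$.

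Now let $Y\in L$. By (a), (1) and (2), the curve $t\mapsto E(tY)x$ shows that $Y(x,r)\in S(x,Cr)$ for some $C=C(x)\ge1$. Write $Y=\sum a_iX_i$. Cramer's rule gives
$$|a_i|\le\Omega(x,Cr)/\Omega(x,r),$$
so $a_i\in\mathcal O$ by (4). Thus the $X_i$ form a basis.

(d) Let $X$ be the matrix with columns $X_i$. Fix a generic $x$, and for $0<\lambda<1$ put
$$\Delta(\lambda,r)=X(x,r)^{-1}X(x,\lambda r).$$
Its entries have absolute value at most $1$, by Cramer's rule. By (4), its inverse is bounded as $r\to0$. Lemma 1, applied in the variable $\lambda$, shows that $\partial_\lambda\Delta$ is bounded as $r\to0$ for some $\lambda$. Since
$$\lambda\Delta^{-1}\partial_\lambda\Delta=(X^{-1}\theta X)(x,\lambda r),$$
the matrix $X^{-1}\theta X$ has entries in $\mathcal O$. Together with Lemma 1(c), this proves (d). ∎

## 4. Exponential charts

This section does not use definability. It is a version of the classical scaling argument of [NSW], with the differential-equation method used in [TW]. We prove the form we need.

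Let $X^r=(X^r_1,\dots,X^r_n)$ be $C^2$ frames on an open set $V\subseteq\mathbb R^n$, with $\|X^r\|_{C^1}\to0$ as $r\to0$. Write $[X^r_i,X^r_j]=\sum_l c_{ij}^lX^r_l$. Assume that $c(x,r)$ converges uniformly to continuous structure constants of nilpotent Lie algebras $\mathfrak g_x$ on $\mathbb R^n$. Let $*=*_x$ be the BCH product of $\mathfrak g_x$, and put $\Phi_{x,r}(u)=\exp(X^ru)x$.

A path $\gamma:[0,1]\to V$ has *control $a$ at scale $r$* if $\dot\gamma=X^r(\gamma)a(t)$.

From now on, assertions are for sufficiently small $r$. Thresholds, constants and $o(1)$ terms are uniform for base points in compact sets and for vectors and controls in bounded sets.

We use Brouwer's theorem in the following form: if $F$ is continuous and $|F-\mathrm{id}|\le\varepsilon$ on the closed $\varepsilon$-ball about $v$, then $F$ takes the value $v$ on that ball.

**Lemma 4.**

(a) $D\Phi_{x,r}(u)=X^r(\Phi_{x,r}u)\,J_{x,r}(u)$, where
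$$J_{x,r}(u)\to J_x(u)=\int_0^1e^{-s\operatorname{ad}u}\,ds.$$

(b) A path starting at $\Phi_{x,r}(u)$ with control $a$ ends at a point $\Phi_{x,r}(u')$ such that, for every constant vector $v$,
$$|u'-u|\le C\|a\|_{L^1},\qquad|u'-u*v|\le C\|a-v\|_{L^1}+o(1).$$

(c) Given $u,u'$, there is $v=(-u)*u'+o(1)$ with $\Phi_{x,r}(u')=\exp(X^rv)\Phi_{x,r}(u)$.

(d) $\Phi_{x,r}$ is an embedding on bounded sets.

*Proof.* (a) Write
$$\partial_s|_{s=0}\Phi_{x,r}(t(u+s\xi))=X^r(\Phi_{x,r}(tu))\,b(t).$$
Equality of mixed partial derivatives gives $b'=\xi-c(u,b)$ and $b(0)=0$, with $c$ evaluated at $(\Phi_{x,r}(tu),r)$. The coefficients converge uniformly to those of $\mathfrak g_x$. This proves (a).

(b) The matrix $J_x(u)$ is unipotent, and $z\mapsto J_x(z)^{-1}v$ is the left-invariant field on $(\mathbb R^n,*)$ generated by $v$. Solutions of $\dot z=J_x(z)^{-1}a(t)$ with bounded data stay bounded on $[0,1]$. This holds for a fixed short time starting from $0$, and then in general by left invariance.

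By (a) and Gronwall's inequality, the solution of
$$\dot z=J_{x,r}(z)^{-1}a(t),\qquad z(0)=u,$$
exists on $[0,1]$, and $u'=z(1)$ satisfies both estimates. By uniqueness of solutions, $\Phi_{x,r}\circ z$ is the given path.

(c) For constant control $v$, the endpoint $z_v(1)$ is continuous in $v$ and equals $u*v+o(1)$. Apply Brouwer's theorem to $v\mapsto(-u)*z_v(1)$ to solve $z_v(1)=u'$.

(d) By (a), $\Phi_{x,r}$ is a local diffeomorphism. Suppose $\Phi_{x,r}(u)=\Phi_{x,r}(u')=y$. Take $v$ from the proof of (c), and put $Y=X^rv$. The integral curve $\gamma$ of $Y$ from $y$ closes at time $1$. With $\varepsilon=\|DY\|_\infty=o(1)$, Gronwall's inequality gives
$$|\dot\gamma(t)-Y(y)|\le(e^\varepsilon-1)|Y(y)|.$$
Integrating gives $Y(y)=0$. Hence $v=0$ and $u'=u$. ∎

## 5. Proof of Theorem A

Let $X=(X_1,\dots,X_n)$ be **any** $\mathcal O$-basis of $L$, and write $X^r=X(\cdot,r)$. By Proposition 3, the structure functions $c_{ij}^l$ and the entries of
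$$X/r,\qquad r^NX^{-1},\qquad A=X^{-1}\theta X$$
lie in $\mathcal O$.

For $a,b\in\mathcal O^n$ we have $[Xa,Xb]=X(c(a,b)+O(r))$. So the limits $\bar c(x)$ satisfy the Jacobi identity and define Lie algebras $\mathfrak g_x$. Brackets of $m$ basis fields lie in $r^m\mathcal O^n\subseteq rL$, so $\mathfrak g_x$ is nilpotent.

Remove a closed definable set of dimension $<n$ so that Lemmas 1 and 2, and Proposition 3(a) for the $X_i$, apply near every remaining point. Lemma 4 then applies locally. We will remove two further such sets, and $M$ will be what remains.

**Step 1: definable charts.** Put $\phi_{x,r}(u)=E(X^ru)x$. A Euclidean segment of length $O(r^m)$ has control $O(r)$, because $X^{-1}=O(r^{-N})$. By (2) and Lemma 4(b),
$$\phi_{x,r}(u)=\Phi_{x,r}(u+o(1)).$$
Lemma 4(d) and Brouwer's theorem give, for each $R$,
$$\begin{aligned}\phi_{x,r}\{|u|\le R\}&\subseteq\Phi_{x,r}\{|u|\le R+1\},\\ \Phi_{x,r}\{|u|\le R\}&\subseteq\phi_{x,r}\{|u|\le R+1\}.\end{aligned}\tag{5}$$

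**Step 2: boxes lie in balls.** By Lemma 4(b),
$$\Phi_{x,r}^{-1}\big(\exp(t_nX_n^r)\cdots\exp(t_1X_1^r)x\big)=t_1e_1*\dots*t_ne_n+o(1)=t+O(|t|^2)+o(1).$$
By Brouwer's theorem, these points, for $|t|\le1$, cover a fixed ball about $0$. Proposition 3(a) gives $d(x,\Phi_{x,r}u)=O(r)$ on that ball. Iterating the flow of $X^ru$, we get
$$d(x,\Phi_{x,r}u)\le C_Rr\qquad(|u|\le R).\tag{6}$$

**Step 3: balls lie in boxes.** Put
$$\mu(x,y,r)=\min\big(1/r,\ \inf\{|u|:\phi_{x,r}(u)=y\}\big),\qquad\mu(x,r)=\sup_{y\in B(x,r)}\mu(x,y,r).$$
Choose definably $g(x,r)\in B(x,r)$ with $\mu(x,g(x,r),r)\ge\mu(x,r)-1$. Then $g\in\Gamma_d$, so $g=\exp(Xa)+O(r^m)$ for some $a\in\mathcal O^n$.

For generic $x$, the point $g(x,r)$ is thus reached from $x$ with bounded control. By Lemma 4(b) and (5), it equals $\phi_{x,r}(u)$ with $u$ bounded. Hence $\mu(x,r)\in\mathcal O$. After removing an exceptional set, Lemma 1 and (5) give
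$$B(x,r)\subseteq\Phi_{x,r}\{|u|\le C\}.\tag{7}$$

**Step 4: change of scale.** The matrix $\Delta=X(x,r)^{-1}X(x,\lambda r)$ solves
$$\lambda\partial_\lambda\Delta=\Delta A(x,\lambda r),\qquad\Delta|_{\lambda=1}=I.$$
So for each $\lambda>0$ it converges, locally uniformly in $x$, to $\delta_\lambda=\lambda^{\bar A(x)}$. By Lemma 4(b),
$$\exp(X^{\lambda r}v)\Phi_{x,r}(u)=\Phi_{x,r}(u*\delta_\lambda v+o(1)).$$
In particular,
$$\Phi_{x,\lambda r}(v)=\Phi_{x,r}(\delta_\lambda v+o(1)).\tag{8}$$
Computing $\exp(X^{\lambda r}v)\Phi_{x,\lambda r}(u)$ at both scales and using injectivity gives $\delta_\lambda(u*v)=\delta_\lambda u*\delta_\lambda v$.

**Step 5: convergence of distances.** Put $\rho_{x,r}(u,u')=d(\Phi_{x,r}u,\Phi_{x,r}u')/r$. We claim that for each $\varepsilon>0$ there is $\eta>0$ such that, for small $r$,
$$|u-u'|\le\eta\quad\Longrightarrow\quad\rho_{x,r}(u,u')\le\varepsilon.\tag{9}$$
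Put $y=\Phi_{x,r}(u)$. Lemma 4(c) and (8) give
$$\Phi_{x,r}(u')=\Phi_{y,r}(v)=\Phi_{y,\lambda r}(\delta_{1/\lambda}v+o(1)),\qquad|v|\le C\eta+o(1).$$
Choose $\lambda$ with $C_1\lambda\le\varepsilon$, where $C_1$ is the constant in (6). Then choose $\eta$ so that the last argument has norm at most $1$. This proves (9).

The definable function $h(x,u,r)=d(x,\phi_{x,r}u)/r$ equals $\rho_{x,r}(0,u)+o(1)$. By (6) and o-minimality it has a finite definable limit, which we denote $\|u\|_x$.

Apply Lemma 1 on $U\times\mathbb R^n$. For generic $x$, and for a dense set of $u$, it gives
$$h(y,v,r)\to\|u\|_x\qquad\text{as }(y,v,r)\to(x,u,0).$$
By (9), the same then holds for every $u$. After removing our last exceptional set, $\|u\|_x$ is continuous in $(x,u)$ and the convergence is locally uniform. Lemma 4(c) now gives
$$\rho_{x,r}(u,u')\to d_x(u,u'):=\|(-u)*u'\|_x.$$
Thus $d_x$ is a continuous left-invariant pseudometric. By (8), $\|\delta_\lambda u\|_x=\lambda\|u\|_x$.

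If $\|u\|_x<1$, then (7) and injectivity imply $|u|\le C$. If $\|u\|_x=0$, this applies to every integer multiple of $u$, so $u=0$. Hence $d_x$ is a metric. By dilation, its closed balls are Euclidean compact. So it is proper and induces the usual topology.

The first inclusion of part 1 follows from (9), and the second is (7). By (7) and (8), each $B(x,Rr)$ lies in the image under $\Phi_{x,r}$ of a bounded set. Uniform convergence of distances then gives the Gromov–Hausdorff convergence in part 2.

**Step 6: eigenvalues and volume.** For fixed $x$, the map $\lambda\mapsto\delta_\lambda$ is definable, being a limit of definable maps. Suppose $\bar A(x)$ had a nonreal eigenvalue, with complex eigenvector $z$. Then $\{\lambda:\delta_\lambda z\in\mathbb Rz\}$ would be infinite, discrete and definable. So all eigenvalues are real.

If $\bar A(x)u=wu$ with $u\ne0$, then $\|\lambda^wu\|_x=\lambda\|u\|_x$. Continuity forces $w>0$. Taking $\lambda^w=2$, the triangle inequality gives $2^{1/w}\le2$, so $w\ge1$. This proves part 3.

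Finally,
$$X_i\log|\det X|=\operatorname{div}X_i+\sum_lc_{il}^l$$
is locally bounded. So $|\det X|$ varies by a bounded factor on each box. Part 1 and Lemma 4(a),(d) give $\operatorname{vol}B(x,r)\asymp|\det X(x,r)|$. The identity $\theta\log|\det X|=\operatorname{tr}A$ gives the rest of part 4. ∎

## 6. Proof of Theorem B

### Part 1

Start with any basis $X$ of $L$. By Miller's theorem, for generic $x$ and $v\ne0$,
$$|X(x,r)^{-1}v|\asymp r^{-w(x,v)},$$
where $w$ takes finitely many values, all in $\Lambda$. The sets
$$H_w(x)=\{v:r^wX(x,r)^{-1}v\text{ is bounded as }r\to0\}$$
form a definable flag of subspaces. Partition $U$, up to a set of smaller dimension, into finitely many open definable sets on which their dimensions are constant. On each, choose a definable frame $Y_1(x),\dots,Y_n(x)$ adapted to the flag, with weights $w_1\le\dots\le w_n$. It is generically $C^k$.

The vectors $p_i=r^{w_i}X^{-1}Y_i$ lie in $\mathcal O^n$ and satisfy $\theta p_i=(w_i-A)p_i$. By Lemma 1(c),
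$$\bar A\bar p_i=w_i\bar p_i.$$
Suppose $\sum_{w_i=w}\alpha_i\bar p_i(x)=0$. Then $\sum_{w_i=w}\alpha_iY_i(x)$ is zero or has weight less than $w$. Since the frame is adapted, all $\alpha_i$ vanish. Eigenspaces for distinct eigenvalues are independent, so all the $\bar p_i$ are independent.

Consequently $(p_1,\dots,p_n)\in GL_n(\mathcal O)$, and
$$L=\bigoplus_i\mathcal O\,r^{w_i}Y_i.$$
Since $L\subseteq r\mathcal O^n$, we have $w_i\ge1$.

Write $[Y_i,Y_j]=\sum b_{ij}^lY_l$. The structure functions of the new basis are $r^{w_i+w_j-w_l}b_{ij}^l$. They lie in $\mathcal O$, so $b_{ij}^l=0$ when $w_l>w_i+w_j$. Thus $Y$ is a weighted frame, and the limits are the structure constants of $\operatorname{gr}_x$.

Apply Section 5 to this basis. Now $\delta_r=\operatorname{diag}(r^{w_i})$ and $\Phi_{x,r}=\operatorname{Exp}_x\circ\,\delta_r$. Taking $r=\max|u_i|^{1/w_i}$ gives
$$d(x,\operatorname{Exp}_xu)=r\big(\|\delta_{1/r}u\|_x+o(1)\big)=(1+o(1))\|u\|_x\asymp r.$$
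Also $\operatorname{vol}B(x,r)\asymp r^{\sum w_i}$. This proves part 1.

### Part 2

The filtration has the intrinsic description
$$H_w(x)=\{\gamma'(0):\gamma(0)=x,\ \gamma'(0)\text{ exists},\ d(x,\gamma(t))=O(|t|^{1/w})\}.\tag{10}$$
Indeed, write $\gamma(t)=\operatorname{Exp}_xu(t)$. The distance bound says that $u_i(t)=O(|t|^{w_i/w})$ for all $i$. This forces $u_i'(0)=0$ when $w_i>w$, and linear curves $u(t)$ realize all the remaining velocities. By (10), Lipschitz $C^1$ maps preserve the filtrations.

Conversely, suppose $Df(H_w)\subseteq H'_w$ for all $w$. Let $y=\operatorname{Exp}_xu$ and $r=q(x,y)$. The vector $Df(Y_i)$ involves only those $Y'_j$ with $w'_j\le w_i$, and $|u_i|\le r^{w_i}$. So the path $t\mapsto f(\operatorname{Exp}_x(tu))$ has bounded control at scale $r$ in the target. Lemma 4(b) and (6) give $d'(f(x),f(y))\le Cr$.

### Bump functions

For any weighted frame, with arbitrary positive weights, Lemma 4 applies locally to $X^r_i=r^{w_i}Y_i$. The function $q$ is symmetric, its small balls have volume comparable to $r^{\sum w_i}$, and Lemma 4(b) gives locally, for some $K\ge1$,
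$$q(x,z)\le K\max(q(x,y),q(y,z)).\tag{11}$$
Define
$$\chi_{z,r}(y)=\max\big(0,\,1-|\delta_{1/r}\operatorname{Exp}_z^{-1}y|_\infty\big).$$
It is positive exactly when $q(z,y)<r$. For $y=\operatorname{Exp}_xu$, we have
$$|\chi_{z,r}(x)-\chi_{z,r}(y)|\le C\sum_i\min(1,|u_i|r^{-w_i}).\tag{12}$$
To see this, we may assume $|\delta_{1/r}u|_\infty\le1$ and, by symmetry, $\chi_{z,r}(x)>0$. Then (12) follows from the first estimate of Lemma 4(b), in the chart $\Phi_{z,r}$ with control $\delta_{1/r}u$.

### Part 3

The map $\operatorname{Exp}_z$ need not be definable. Let $T_z$ be its Taylor polynomial at $0$ of degree $\ell=\lceil w_n\rceil$. This is definable in $z$ and is a diffeomorphism on a fixed small ball, locally uniformly in $z$.

The map $T_z^{-1}\operatorname{Exp}_z$ has the same $\ell$-jet at $0$ as the identity. Since $1\le w_i\le\ell$, the map
$$\delta_{1/r}T_z^{-1}\operatorname{Exp}_z\delta_r$$
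and its inverse converge to the identity in $C^1$ on bounded sets. Replacing $\operatorname{Exp}$ by $T$ therefore gives definable functions $\tilde q\asymp q$ and $\tilde\chi_{z,r}$, and the latter still satisfy (12).

Fix a small $r_0$ and then a sufficiently small ball $V$ about the given point. On $V$ put
$$d(x,y)=\sup_{z\in V,\ 0<r<r_0}r\,|\tilde\chi_{z,r}(x)-\tilde\chi_{z,r}(y)|.$$
This is a definable pseudometric. Since $\min(1,s)\le s^{1/w_i}$, (12) gives $d\le Cq$. Taking $z=x$ and $r=\tilde q(x,y)$ gives $d\ge\tilde q$. So $d$ is a metric and $d\asymp q$. ∎

## 7. Applications

### Proof of Corollary C

Take $k\ge\max(2,\dim Z)$ and work in the interior of a stratum. Identify $H_1(x)$ with the weight-one layer of $\operatorname{gr}_x$. On this layer $\|\cdot\|_x$ is positive definite, symmetric and homogeneous. It is subadditive because the group powers $((a/j)*(b/j))^j$ converge to $a+b$. So it is a norm, continuous and definable in $x$.

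A $d$-Lipschitz curve is locally Euclidean Lipschitz. By (10), it is tangent to $H_1$ almost everywhere.

Conversely, suppose $\dot\gamma=\sum_{w_i=1}a_i(t)Y_i$ with $a$ bounded and measurable. The path $s\mapsto\gamma(t+rs)$ has control $a(t+rs)$ at scale $r$. By Lemma 4(b) and Theorem A, $\gamma$ is locally $d$-Lipschitz, and its metric speed is $\|a(t)\|_{\gamma(t)}$ at Lebesgue points of $a$.

Thus $d$-length equals sub-Finsler length. Since $d$ is a length metric, the two distances agree locally.

The space $G_x$ is a proper limit of length spaces, so it is geodesic. We have $\|u\|_x\asymp\max|u_i|^{1/w_i}$. As in (10), Lipschitz curves in $G_x$ are therefore tangent almost everywhere to the left translates of the weight-one layer. So this layer generates $\operatorname{gr}_x$, and $G_x$ is a Carnot group. By induction on $j$, brackets of length at most $j$ of sections of $H_1$ span $H_j$. Hence $H_1$ is equiregular and bracket-generating. ∎

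### Proof of Theorem D

**1 ⇒ 2.** Rescale a local embedding and pass to a subsequential limit, using Theorem A.

**2 ⇒ 3.** This is a blow-up argument in the spirit of Pansu and Semmes [Pa, Sem]. Let $f:G_x\to\mathbb R^l$ be bi-Lipschitz, and let $\xi$ have weight one. Each curve $t\mapsto g*t\xi$ is Lipschitz. So the derivative $\xi f$ exists almost everywhere and is bounded.

Haar measure is doubling, so $\xi f$ has a Lebesgue point $g_0$, with value $v$. The maps
$$f_r(g)=\frac{f(g_0*\delta_rg)-f(g_0)}r$$
subconverge locally uniformly to a bi-Lipschitz map $f_0$, and $\xi f_r\to v$ in $L^1_{\mathrm{loc}}$. Integrating along $\xi$ gives
$$f_0(g*t\xi)=f_0(g)+tv.$$
Hence, for each $g$, the distance $d_x(t\xi,g*t\xi)=\|e^{-t\operatorname{ad}\xi}g\|_x$ is bounded in $t$. The polynomial $e^{-t\operatorname{ad}\xi}g$ is then constant, so $[\xi,g]=0$.

**3 ⇒ 1.** We perturb the weights and then adapt Assouad's construction [As].

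Centrality says that $[H_1,H_w]\subseteq H_{<1+w}$. So for small $\eta>0$ we may replace each weight $1$ by $1-\eta$, keep the other weights, and still have a weighted frame. Let $w'_i$, $q'$ and $\chi'$ be the corresponding data, with constant $K$ in (11). On a small neighbourhood $V$,
$$d(x,y)\asymp|x-y|+q'(x,y).\tag{13}$$

Choose $\varepsilon>0$ such that $q'(z,x)\le\varepsilon r$ implies $\chi'_{z,r}(x)\ge1/2$. For $r_j=2^{-j}$, with $j\ge j_0$ large, take a maximal $\varepsilon r_j$-separated subset of $(V,q')$. By volume counting, it can be coloured with a number of colours independent of $j$ so that points of equal colour are more than $2K^3r_j$ apart.

Let $F_j$ have one coordinate for each colour, namely the sum of the $\chi'_{z,r_j}$ over points $z$ of that colour. At each point, at most one summand is nonzero. So the $F_j$ are uniformly bounded and satisfy (12) for the weights $w'$. Moreover,
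$$Kr_j\le q'(x,y)\le2Kr_j\quad\Longrightarrow\quad|F_j(x)-F_j(y)|\ge\tfrac12.\tag{14}$$
Indeed, some bump is at least $1/2$ at $x$, and by (11) every bump of that colour vanishes at $y$.

For a large integer $p$, put
$$F=(F^{(0)},\dots,F^{(p-1)}),\qquad F^{(a)}=\sum_{j\ge j_0,\ j\equiv a\ (\mathrm{mod}\ p)}r_jF_j.$$
Let $y=\operatorname{Exp}_xu$. Summing geometric series gives
$$\sum_jr_j\min(1,|u_i|r_j^{-w_i'})\le C|u_i|^{1/w_i}.$$
For $w_i=1$ this uses $\sum_j r_j^\eta<\infty$. Thus $F$ is $d$-Lipschitz.

For distinct, sufficiently close $x,y$, choose $j$ as in (14). By (12), the other indices congruent to $j$ modulo $p$ contribute at most
$$C\big(2^{-\kappa p}q'(x,y)+|x-y|\big).$$
Here $C$ is independent of $p$, and $\kappa>0$ is the minimum of $1$ and the positive numbers $w_i-1$. For large $p$ we obtain, with $c>0$,
$$|F(x)-F(y)|\ge c\,q'(x,y)-C|x-y|.$$
By (13), the map $x\mapsto(x,F(x))$ is bi-Lipschitz on a smaller neighbourhood. ∎

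## References

[As] P. Assouad, *Plongements lipschitziens dans $\mathbb R^n$*, Bull. Soc. Math. France 111 (1983).

[Be] V. N. Berestovskiĭ, *Homogeneous manifolds with intrinsic metric I*, Siberian Math. J. 29 (1988).

[KV] M. Karmanova, S. Vodopyanov, *Geometry of Carnot–Carathéodory spaces, differentiability and coarea formula*, arXiv:0804.3291.

[LD1] E. Le Donne, *Geodesic manifolds with a transitive subset of smooth biLipschitz maps*, arXiv:0804.0403.

[LD2] E. Le Donne, *Metric spaces with unique tangents*, arXiv:1012.2210.

[MW] J. Maříková, E. Walsberg, *Hausdorff dimension of metric spaces definable in o-minimal expansions of the real field*, Fund. Math.; earlier version arXiv:1510.07196.

[Mil] C. Miller, *Expansions of the real field with power functions*, Ann. Pure Appl. Logic 68 (1994).

[Mit] J. Mitchell, *On Carnot–Carathéodory metrics*, J. Differential Geom. 21 (1985).

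[NSW] A. Nagel, E. M. Stein, S. Wainger, *Balls and metrics defined by vector fields I*, Acta Math. 155 (1985).

[Pa] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).

[Se] S. Selivanova, *Metric geometry of nonregular weighted Carnot–Carathéodory spaces*, arXiv:1206.6608.

[Sem] S. Semmes, *On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights*, Rev. Mat. Iberoam. 12 (1996).

[TW] T. Tao, J. Wright, *$L^p$ improving bounds for averages along curves*, J. Amer. Math. Soc. 16 (2003).

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

[W1] E. Walsberg, *On the topology of metric spaces definable in o-minimal expansions of fields*, arXiv:1510.07291.

[W2] E. Walsberg, *Metric Geometry in a Tame Setting*, PhD thesis, UCLA, 2015.

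[YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
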